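# Proof of criticality of the half-odd-integer spin antiferromagnetic Heisenberg chains

Claude

*Autonomous unpublished manuscript*

> Starting from the Lee–Yang theorem, we prove that the nearest-neighbor Heisenberg chain is critical for $S=3/2$ and for every other half-odd-integer spin. The chain does not dimerize, the ground states of rings converge to a pure gapless state, and the spin correlations decay algebraically. The first excited level of a ring of $N$ sites contains a triplet, whose gap is of order exactly $1/N$. The main tool is an inequality that bounds every connected correlation by the spin correlation.

Haldane predicted that antiferromagnetic Heisenberg chains are gapped for integer spin and critical for half-odd-integer spin [1]. Both statements are now theorems for the smallest spins. The $S=1$ gap was proved recently [2]. For $S=1/2$, power-law decay follows from a planar loop representation [3], and this has been extended to anisotropic chains [4]. For $S\geq3/2$ neither that representation nor the Bethe ansatz is available, and the evidence is numerical. Hallberg, Wang, Horsch and Moreo [5] studied $S=3/2$ chains of up to 60 sites. They found a central charge $c=1.00\pm0.01$ and a correlation exponent $\eta=1.02\pm0.02$. Later density-matrix studies treated entanglement and anisotropy [6].

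The rigorous results for general half-odd-integer spin exclude Néel order [7] and exclude a unique ground state with a gap [8,9]. They allow both of the following possibilities:

(a) Translation symmetry is unbroken, the spin excitations are gapless, and the correlations decay as a power.

(b) The chain dimerizes, the low-lying state of Refs. [8,9] is a second singlet, and the spin excitations have a gap.

Symmetry cannot decide between them. Numerically, a three-site coupling of about 6% is enough to dimerize the $S=3/2$ chain [10]. Fits to finite chains cannot exclude a very weak dimerization, nor can they cover all $S$. To our knowledge, (b) has not been rigorously excluded for any $S\ge3/2$.

Here we prove (a). Let $H=\sum_x{\bf S}_x\cdot{\bf S}_{x+1}$ on a ring of even length $N\ge4$. Its ground state $\Omega$, of energy $E_0$, is a nondegenerate singlet [11]. We write $\kappa=S(S+1)$, and $C$ denotes positive constants that depend only on $S$. For every half-odd-integer $S$ we establish the following.

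(i) The first excited level contains a triplet, and its energy $E_t$ satisfies
$$\frac2N\le E_t-E_0\le\frac{4\pi^2S(S+\frac12)}{3N}.\tag{1}$$

(ii) As $N\to\infty$ the ground states converge to a pure, translation-invariant state. In its Hilbert space the ground state is nondegenerate and there is no gap. Moreover, no ground state of the infinite chain, however it is obtained, has dimer order.

(iii) In the limiting state, $\omega(l)=\langle S^3_0S^3_l\rangle$ satisfies, with $\alpha=1/(\pi\sqrt\kappa)$,
$$|\omega(l)|\le Cl^{-\alpha},\qquad \sum_{l\ge1} l\,|\omega(l)|=\infty,\qquad |\omega(l)|\ge C^{-1}l^{-4}\quad(l\text{ odd}).\tag{2}$$
The connected correlations of all local operators are $O(l^{-\alpha})$.

The proof uses two auxiliary parameters. We give the bond $(x,x+1)$ the strength $J_x=1+(-1)^x\delta$, with $|\delta|\le1/2$. We also add a staggered field,
$$H_h=H-hM,\qquad M=\sum_xn_x,\qquad n_x=(-1)^xS^3_x.$$
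A tilde means that the ground-state energy has been subtracted. At $h=0$ we put $G(x,y;\tau)=\langle n_xe^{-\tau\tilde H}n_y\rangle$.

We need the Lee–Yang theorem in the following form [12,13]. Take any product of factors $e^{-tH}$ with $t\ge0$, factors $e^{\pm S^1_x}$, and factors $e^{a_jn_{x_j}}$. Its trace is $e^{S\sum a_j}P(z)$, where $z_j=e^{-a_j}$ and $P$ has degree at most $2S$ in each variable. Then $P$ either vanishes identically or has no zero in the polydisk $|z_j|<1$. With $H_h$ in place of $H$, the same holds jointly in $z$ and in ${\rm Re}\,h>0$.

To obtain this form, rotate the odd spins by $\pi$ about axis 2 and represent each spin by $2S$ symmetrized spins $1/2$. Attach to a matrix $A$ the polynomial $\sum A_{ss'}z^sw^{s'}$, where $s_i=0$ denotes an up spin and $s_i=1$ a down spin. Being zero-free in the polydisk, or identically zero, is preserved by matrix products, traces, identification of variables and limits [12,14]. The property holds for the bond factors and for ferromagnetic exchange [13], hence also for the symmetrizers. It is immediate for the one-site factors. The Trotter formula then gives the statement.

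The theorem has recently been used to prove gaps at $h>0$ [15]. We use it at $h=0$ to bound all correlations by $G$. Bounds of this type are familiar for classical ferromagnets, where they come from the FKG inequality [16]. Our argument needs only the location of the zeros.

We begin with an inequality for polynomials. Let
$$Z(a,b)=e^{S(\sum a_j+\sum b_k)}P(z,w),\qquad z_j=e^{-a_j},\quad w_k=e^{-b_k},$$
where $P$ is zero-free in the polydisk and has degree at most $2S$ in each variable. Let $d$ and $d'$ be $2S$ times the numbers of variables $a$ and $b$. Put $\partial=\sum_j\partial/\partial a_j$ and $\partial'=\sum_k\partial/\partial b_k$. Suppose that $Z(0,0)=1$, that $\partial Z(0,0)=0$, and that $|Z|\le\Gamma$ for imaginary arguments. We claim that for imaginary $a,b$,
$$|Z(a,b)-Z(a,0)Z(0,b)|\le C\,\Gamma^2dd'\epsilon,\qquad\epsilon={\rm Re}\,\partial\partial'Z(0,0).\tag{3}$$

In one variable, a function of this type has the form $f(a)={\rm const}\cdot e^{ad/2}\prod_{j=1}^d(1-\lambda_je^{-a})$ with $|\lambda_j|\le1$. Wherever $f(i\theta)\neq0$,
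$${\rm Re}\,\frac{f'(i\theta)}{f(i\theta)}=\frac12\sum_j\frac{1-|\lambda_j|^2}{|e^{i\theta}-\lambda_j|^2}\ge0.\tag{4}$$

Let $F(\xi)$ be $\partial Z/Z$ evaluated at $a=0$ with all $w_k=\xi$. By Hurwitz's theorem $F$ is analytic for $|\xi|<1$, and by Eq. (4) ${\rm Re}\,F\ge0$. As $\xi\uparrow1$ we have ${\rm Re}\,F(\xi)=\epsilon(1-\xi)+O((1-\xi)^2)$. Harnack's inequality, ${\rm Re}\,F(\xi)\ge{\rm Re}\,F(0)(1-\xi)/(1+\xi)$, therefore gives $0\le{\rm Re}\,F(0)\le2\epsilon$.

Now apply Eq. (4) at $w=0$ with all $a_j$ equal. Since $|1-\lambda_j|\le2$, we find
$$\sum_j(1-|\lambda_j|^2)\le16\epsilon,\qquad\text{hence}\qquad\prod_j|\lambda_j|^2\ge1-16\epsilon.\tag{5}$$

We may assume $\gamma=128dd'\epsilon\le1/10$, since otherwise Eq. (3) is trivial. Fix $z^0,w^0$ with entries of modulus one, and set $q(\zeta,\xi)=P(\zeta z^0,\xi w^0)/P(0,0)$. We use Theorem 2.1 of Ref. [17]: a polynomial of bidegree $(d_1,d_2)$ with $q(0,0)=1$ and no zero in the bidisk can be written as
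$$q(\zeta,\xi)=\det\left[1-T(\zeta1_{d_1}\oplus\xi1_{d_2})\right],\qquad\|T\|\le1.$$

Only one monomial of $P$ contributes to the coefficient of $\zeta^d\xi^0$. That coefficient therefore has modulus $\prod|\lambda_j|$ for every $z^0$. Thus $d_1=d$, and the first diagonal block of $T$ obeys $|\det T_{11}|^2\ge1-16\epsilon$. Since $T$ is a contraction, the Hilbert–Schmidt norms of its off-diagonal blocks satisfy
$$\|T_{12}\|_2^2,\ \|T_{21}\|_2^2\le{\rm Tr}(1-T_{11}T_{11}^\dagger)\le-\ln|\det T_{11}|^2\le32\epsilon.$$
Taking a Schur complement gives
$$\frac{q(\zeta,\xi)}{q(\zeta,0)q(0,\xi)}=\det\left[1-\zeta\xi(1-\zeta T_{11})^{-1}T_{12}(1-\xi T_{22})^{-1}T_{21}\right].$$

For $|\zeta|=1-1/(2d)$ and $|\xi|=1-1/(2d')$, the subtracted matrix has trace norm at most $\gamma$. The determinant is then within $e^\gamma-1$ of one. On the tori with these radii, $P(z,w)$ thus equals $P(z,0)P(0,w)/P(0,0)$ up to a relative error $O(\gamma)$. Since $|P|\le\Gamma$ there,
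$$|P(z,w)P(z',w')-P(z,w')P(z',w)|\le C\gamma\Gamma^2.$$
The polynomial on the left has degree at most $2d$ in $(z,z')$ and $2d'$ in $(w,w')$. On dilating to the unit tori, its maximum grows by at most $(1-1/2d)^{-2d}(1-1/2d')^{-2d'}\le16$. Setting all $z'_j=w'_k=1$ proves Eq. (3).

To apply this to the chain, let $X$ and $Y$ be sets of sites, which may overlap. Let $U$ and $V$ be products of rotations about axis 3, through arbitrary angles, on $X$ and $Y$. The expectation $\langle Ue^{-\tau\tilde H}V\rangle$ is a zero-temperature limit of the traces above, and $\langle n_x\rangle=0$. Equation (3) with $\Gamma=1$ gives
$$|\langle Ue^{-\tau\tilde H}V\rangle-\langle U\rangle\langle V\rangle|\le C|X||Y|\sum_{x\in X,\,y\in Y}G(x,y;\tau).\tag{6}$$

For general operators we introduce
$$W_X(a)=\prod_{x\in X}e^{a_{x1}n_x}e^{a_{x2}n'_x}e^{a_{x3}n_x},\qquad n'_x=e^{S^1_x}n_xe^{-S^1_x}=(-1)^x(S^3_x\cosh1-iS^2_x\sinh1).$$
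As $a$ ranges over any open set of imaginary values, these span all operators on $X$. Indeed, varying $a_{x1}$ and $a_{x3}$ isolates each matrix element of $e^{a_{x2}n'_x}$. None of these vanishes identically, because $n'_x$ is tridiagonal with nonzero entries next to the diagonal.

For $Z=\langle W_X(a)e^{-\tau\tilde H}W_Y(b)\rangle$, rotation invariance gives $\partial Z(0,0)=0$ and $\epsilon=(5+4\cosh1)\sum G$. Expanding in a finite basis of $W$'s, we obtain for all $A$ on $X$ and $B$ on $Y$
$$|\langle Ae^{-\tau\tilde H}B\rangle-\langle A\rangle\langle B\rangle|\le C_{|X|,|Y|}\|A\|\|B\|\sum_{x\in X,\,y\in Y}G(x,y;\tau).\tag{7}$$
The constant does not depend on $N$, $\delta$, $\tau$ or the positions of the sites. In particular, dimer correlations cannot decay more slowly than spin correlations.

To order the levels, take $X$ and $Y$ to be the whole ring. Let $\psi\perp\Omega$ be an eigenstate of energy $E$, and choose $B=A^\dagger=|\psi\rangle\langle\Omega|$. Since $M\Omega$ has total spin one, Eq. (7) gives
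$$e^{-\tau(E-E_0)}\le C_N\langle Me^{-\tau\tilde H}M\rangle\le C_N'e^{-\tau(E_t-E_0)},$$
where $E_t$ is the lowest triplet energy. Letting $\tau\to\infty$ shows that $E\ge E_t$, for every $\delta$.

At $\delta=0$ the twisted state $\exp(2\pi i\sum_xxS^3_x/N)\Omega$ is orthogonal to $\Omega$ [8,9]. Its excess energy is $\frac23|E_0|(1-\cos\frac{2\pi}N)$, which is therefore at least $E_t-E_0$. Writing $H=\frac12\sum_x{\bf S}_x\cdot({\bf S}_{x-1}+{\bf S}_{x+1})$ shows that $|E_0|\le NS(S+\frac12)$. This proves the upper bound in Eq. (1).

The lower bound comes from Gaussian domination [18]. For real $h$ and $b_x$,
$$\tilde H_h\ge\sum_x\left[b_x(S^1_x+S^1_{x+1})-\frac{b_x^2}{2J_x}\right].\tag{8}$$
The usual proof allows our $h$ and $\delta$, as we now recall. Let $E(b)$ be the lowest eigenvalue of $H_h$ minus the sum on the right. After the sublattice rotation the field is uniform. Up to one-site terms independent of $b$, each bond becomes
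$$J_x\left[\tfrac12(S^1_x-S^1_{x+1}\mp b_x/J_x)^2-(iS^2_x)(iS^2_{x+1})-S^3_xS^3_{x+1}\right],$$
and all the matrices appearing here are real.

Reflection through any pair of opposite bonds preserves $J_x$. The reflection inequality of Ref. [18] then gives $2E(b)\ge E(b^L)+E(b^R)$. Here $b^L$ and $b^R$ are obtained by reflecting one half of $b$, and they vanish on the two cut bonds. Choose a minimizer of $E(b)$ with as many zero entries as possible. Cutting through a nonzero entry would produce a minimizer with more zeros. Hence $b=0$ is a minimizer, which is Eq. (8).

Take $h=0$ and $b_x=2J_x/N$, and evaluate Eq. (8) in the triplet state with $\sum_xS^1_x=1$. This gives $E_t-E_0\ge2/N$ for every $\delta$ and completes (i).

To bound $G$ from above we combine Eq. (8) with the complex rotations of McBryan and Spencer [19], which we let depend on imaginary time. For a real function $\phi_x(t)$ put $\bar\phi_x=(\phi_x+\phi_{x-1})/2$ and $Q(\phi)=\sum_x\bar\phi_xS^1_x$. The propagator
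$${\cal U}(t,s)=e^{Q(\phi(t))}e^{-(t-s)\tilde H_h}e^{-Q(\phi(s))}$$
has generator $Q(\dot\phi)-e^Q\tilde H_he^{-Q}$. In the Hermitian part, the conjugation multiplies the transverse exchange by $\cosh(\bar\phi_{x+1}-\bar\phi_x)$ and the field by $\cosh\bar\phi_x$. Using Eq. (8) with $b=\dot\phi/2$, we find for $h\geq0$ that $\|{\cal U}(t,s)\|\le\exp\int_s^t{\cal L}$, where
$${\cal L}=\sum_x\left[\frac{\dot\phi_x^2}{8J_x}+\kappa J_x\left(\cosh(\bar\phi_{x+1}-\bar\phi_x)-1\right)+hS(\cosh\bar\phi_x-1)\right].$$

Let $S^\pm=S^2\pm iS^3$, so that $e^QS^\pm_xe^{-Q}=e^{\pm\bar\phi_x}S^\pm_x$. Suppose $\phi$ vanishes at large $|t|$. Writing ground-state expectations in terms of ${\cal U}$, we obtain
$$|\langle S^+_x\rangle|\le Ce^{\bar\phi_x(0)+\int{\cal L}},\qquad|\langle S^-_ye^{-\tau\tilde H_h}S^+_x\rangle|\le Ce^{\bar\phi_x(0)-\bar\phi_y(\tau)+\int{\cal L}}.\tag{9}$$

Let $\rho=(x^2+4\kappa t^2)^{1/2}$ and $1\le R\le N/3$. For $0<\nu<1$, consider the profile $\phi=\pm\nu\ln[R/\max(\rho,1)]$ for $\rho\le R$, and $\phi=0$ outside. At $\delta=0$ the first two terms of ${\cal L}$ integrate to
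$$\frac{\sqrt\kappa}{4}\,2\pi\nu^2\ln R+O(1)=\frac{\nu^2}{2\alpha}\ln R+O(1).$$
The lattice corrections are bounded because they are $O(\rho^{-3})$ inside the region and $O(R^{-2})$ along its edge. For $|\delta|\le1/2$ these two terms are at most doubled. The field term contributes $O(hR^2)$.

At $h=\delta=0$, place disjoint profiles with $\nu=\alpha$ at the two operators, negative at $S^+$ and positive at $S^-$. Take $R$ to be one third of their $\rho$-distance. For large enough $N$, Eq. (9) gives
$$G(x,y;\tau)\le C(|x-y|+\tau)^{-\alpha}.\tag{10}$$

Next let $\langle\cdot\rangle_h$ be the zero-temperature limit of the Gibbs state of $H_h$. By symmetry $m(h)=\langle n_x\rangle_h$ does not depend on $x$. A single profile with $\nu=\alpha/2$ and $R=\min(h^{-1/2},N/3)$ gives $m(h)\le CR^{-\alpha/4}$ for $0<h\le1$.

For very small $h$ we use the gap instead. Let $\psi_\perp$ be the part of a normalized ground state of $H_h$ that is orthogonal to $\Omega$. In that state $(2/N)\|\psi_\perp\|^2\le\langle\tilde H\rangle\le h\langle M\rangle$ and $\langle M\rangle\le2NS\|\psi_\perp\|$. Hence $m(h)\le2S^2N^2h$. Using this for $h<N^{-3}$, we get, uniformly in $\delta$,
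$$\int_0^h\frac{m(h')}{h'}\,dh'\le C\left(h^{\alpha/8}+N^{-\alpha/4}\ln N\right).\tag{11}$$

To construct the infinite chain we show that this integral controls the effect of the field on every local operator. Fix $X$, and let $Z_h(a)$ be the Gibbs expectation of $W_X(a)$ for $H_h$ at a positive temperature. Choose $0<s_0\le1/4$ so that $\|W_X(a)-1\|\le1/2$ whenever all $|a_j|\le4s_0$. For real $h$, $Z_h$ has no zero in that region.

By the Lee–Yang and Hurwitz theorems, $Z_h(i\theta)\ne0$ for all ${\rm Re}\,h>0$ and $0\le\theta_j\le s_0$. Let $\Phi(\theta,h)=\ln Z_h(i\theta)$, with $\Phi(0,h)=0$. By Eq. (4), ${\rm Im}\,\Phi$ is nondecreasing in each $\theta_j$. So $\Phi(\theta,\cdot)$ maps the right half-plane into the closed upper half-plane. For $h>0$ the Schwarz–Pick lemma gives $|\partial_h\Phi|\le{\rm Im}\,\Phi/h$.

For real $h$, ${\rm Im}\,\Phi$ is largest when all $\theta_j=s_0$. There it is the integral of Eq. (4) along the diagonal. The absence of zeros for $|a|\le4s_0$ implies $|1-\lambda_j|\ge2s_0$, so $|e^{i\theta}-\lambda_j|\ge|1-\lambda_j|/2$ along the way. The integrand is thus at most four times its value at $\theta=0$, which is $(2+\cosh1)\sum_{x\in X}\langle n_x\rangle$.

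Vitali's theorem lets us pass to zero temperature, where we get $|\partial_h\Phi|\le C_{|X|}m(h)/h$. The state is continuous at $h=0$ because $\Omega$ is nondegenerate. We integrate over $h$, use Eq. (11), and expand an arbitrary local $A$ in the $W_X(i\theta)$. The result is
$$|\langle A\rangle_h-\langle A\rangle_0|\le C_A\left(h^{\alpha/8}+N^{-\alpha/4}\ln N\right).\tag{12}$$

For large $h$, $H_h/h$ is a weak short-range perturbation of independent spins, each with a nondegenerate gapped ground state. Such a system has a unique infinite-volume ground state [20]. Along any sequence $N_k\to\infty$, $\delta_k\to\delta$, the functions $\Phi$ therefore converge for large $h$, to a limit that is independent of the sequence. By Vitali's theorem, used here as in Ref. [21], the same is true for all $h>0$. Equation (12) extends this to $h=0$.

Thus the zero-field ground states converge, and the limit is continuous in $\delta$. At $\delta=0$ it inherits the translation, reflection and rotation symmetries of the rings.

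Now let $\langle\cdot\rangle'$ be any ground state of the infinite uniform chain, meaning that $\langle A^\dagger[H,A]\rangle'\ge0$ for all local $A$. Its energy cannot be lowered by a change within a finite region [22]. Hence its restriction to $N$ consecutive sites has ring energy at most $E_0+C$. With ${\cal D}=\sum_x(-1)^x{\bf S}_x\cdot{\bf S}_{x+1}$, the variational principle gives
$$\delta\langle{\cal D}\rangle_\delta\le E_0(\delta)-E_0(0)\le\delta\langle{\cal D}\rangle'+C.$$
Divide by $N|\delta|$, let $N\to\infty$, and then let $\delta\to0$ from either side. The left side tends to zero by continuity in $\delta$. So $\langle{\cal D}\rangle'/N\to0$, and there is no dimer order.

From here on $h=\delta=0$. Real-time correlations of local operators converge along with the state [22]. Their spectral measures, which are supported on $[0,\infty)$, therefore converge weakly. It follows that Eqs. (6), (7) and (10) hold in the infinite chain. This gives the upper bounds in (iii).

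It also gives $\langle A^\dagger e^{-\tau\tilde H}A\rangle\to|\langle A\rangle|^2$ as $\tau\to\infty$, for all local $A$. The kernel of $\tilde H$ is thus one-dimensional. In a ground-state representation $e^{it\tilde H}$ lies in the weak closure of the observables [22], so the state is pure.

To show that there is no gap we use a local twist [9,23]. Let $\theta_x=\pi(1+x/L)$ for $|x|\le L$, with $\theta_x=0$ to the left and $\theta_x=2\pi$ to the right. Put $U=\prod_{|x|<L}e^{i\theta_xS^3_x}$. The reflection $x\to-x$, combined with a rotation by $\pi$ about axis 1, maps $U$ to
$$\prod_{|x|<L}e^{i(\theta_x-2\pi)S^3_x}=-U,$$
because the product contains an odd number of half-odd-integer spins. Hence $\langle U\rangle=0$.

On the other hand, $\langle U^\dagger\tilde HU\rangle\le2L\kappa(1-\cos\frac\pi L)\le\pi^2\kappa/L$. There is therefore no gap, which completes (ii). The spin excitations themselves are gapless, since Jensen's inequality and Eq. (6) give
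$$e^{-\pi^2\kappa}\le\langle U^\dagger e^{-L\tilde H}U\rangle\le CL^4G(0,0;L).$$

It remains to bound $\omega(l)$ from below. We use the idea that bounded spin fluctuations force translation symmetry to break [24]. For a finitely supported real function $f$, let $f'_x=f_{x+1}-f_x$ and ${\cal V}(f)=\langle(\sum_xf_xS^3_x)^2\rangle$.

On a ring, Eq. (8) at second order gives $\langle Q\tilde H^{-1}Q\rangle\le\|f\|_2^2/8$ for $Q=Q(f)$. The double commutator gives $\langle Q\tilde HQ\rangle\le\kappa\|f'\|_2^2/2$. Also, $Q$ differs from $\sum f_xS^1_x$ by at most $S\|f'\|_1/2$ in norm. The Schwarz inequality and rotation invariance yield, as in Ref. [7],
$${\cal V}(f)\le C\left(\|f\|_2\|f'\|_2+\|f'\|_1^2\right).\tag{13}$$

Reflection positivity through a bond [18] says that the matrix $-\omega(i+j+1)$, $i,j\ge0$, is positive semidefinite. Since $\omega(l)\to0$, Hamburger's theorem provides a finite positive measure $\mu$ on $(-1,1)$ with
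$$\omega(l)=-\int r^{l-1}d\mu(r),\qquad l\ge1.\tag{14}$$
When $f$ is the indicator of $n$ consecutive sites, Eq. (13) gives ${\cal V}(f)/n\to0$. Monotone convergence for $r\ge0$ and bounded convergence for $r<0$ turn this into the sum rule $\omega(0)=2\int d\mu/(1-r)$.

With $u=1-r$, we can therefore write ${\cal V}(f)=\int K_f\,d\mu$, where
$$K_f=\sum_{l\ge1}r^{l-1}\sum_x(f_{x+l}-f_x)^2=\frac1{u^2}\sum_{x,y}r^{|x-y|}f'_xf'_y\ge0.\tag{15}$$

Choose $f_x=\theta_x-\theta_{x-n}$ with $n\ge3L$, and let $U_n$ be $U$ translated by $n$. Then $UU_n^\dagger=\pm\exp(i\sum f_xS^3_x)$. Since $\langle U\rangle=0$, Eq. (6) gives
$$1-\tfrac12{\cal V}(f)\le|\langle UU_n^\dagger\rangle|\le CL^4\max_{l\ge n-2L}|\omega(l)|.\tag{16}$$
Here $f'=\pm\pi/L$ on two intervals of $2L$ bonds. Summing the geometric series in Eq. (15) gives $K_f\le Cu^{-2}\min(1,1/(Lu))$, uniformly in $n$.

Suppose that $\sum l|\omega(l)|$ were finite. Summing Eq. (14) over odd $l$ would give $\int u^{-2}d\mu<\infty$. By dominated convergence, some $L$ would then have ${\cal V}(f)\le1$ for all $n$. This contradicts Eq. (16) as $n\to\infty$, so the sum diverges.

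For the pointwise bound take $n=3L$. Using $\sum f'_x=0$ and $|r^j-1|\le ju$, we now have
$$K_f\le C\min\left(\frac Lu,\frac1{Lu^3}\right).$$
Conversely, for $L\ge2$ and $u\le1/L$, the terms with $l\ge5L$ in Eq. (15) give $K_f\ge L^2/C$. Since ${\cal V}(f)\le C$ by Eq. (13), it follows that $\mu(u\le s)\le Cs^2$ for all $s>0$.

Let $\Lambda>1$, and let $L\ge2\Lambda$ be odd. Summing over dyadic intervals shows that the regions $u<1/(\Lambda L)$ and $u>\Lambda/L$ contribute at most $C/\Lambda$ to ${\cal V}(f)$. Between them $K_f\le C\Lambda L^2$, while Eq. (14) gives $\mu(u\le\Lambda/L)\le e^{2\Lambda}|\omega(L)|$. Hence
$${\cal V}(f)\le C/\Lambda+C\Lambda e^{2\Lambda}L^2|\omega(L)|.$$

Fix $\Lambda$ so that the first term is at most $1/2$. If ${\cal V}(f)>1$, then $|\omega(L)|\ge C^{-1}L^{-2}$. If ${\cal V}(f)\le1$, then Eq. (16) gives $|\omega(L)|\ge C^{-1}L^{-4}$, because Eq. (14) implies $|\omega(l)|\le|\omega(L)|$ for $l\ge L$. The same monotonicity covers the small odd distances. This completes (iii).

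To summarize, the critical behavior found numerically for $S=3/2$ in Ref. [5] holds for every half-odd-integer spin, with no assumption of conformal invariance and no extrapolation in size. The dimerized alternative (b) is excluded. The ordering of the triplet below the excited singlet, which field theory attributes to a marginally irrelevant coupling, holds as a non-strict inequality on every even ring. For $S=3/2$ we have $2\le N(E_t-E_0)\le4\pi^2$, compared with the asymptotic value $\pi v\approx12.2$ implied by the velocity of Ref. [5].

Two questions remain open. We have not proved that $c=1$ or $\eta=1$: if the exponent exists, Eq. (2) shows only that $\alpha\le\eta\le2$. We have also not proved that the limiting state is the only ground state of the infinite chain.

---

[1] F. D. M. Haldane, Phys. Lett. A **93**, 464 (1983); Phys. Rev. Lett. **50**, 1153 (1983).

[2] OpenAI, *The periodic spin-one Haldane gap*, preprint (2026). See also H. Tasaki, arXiv:2610.34330.

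[3] H. Duminil-Copin, J.-H. Li and I. Manolescu, Electron. J. Probab. **23**, 96 (2018).

[4] K. Ryan, arXiv:2608.21306.

[5] K. Hallberg, X. Q. G. Wang, P. Horsch and A. Moreo, Phys. Rev. Lett. **76**, 4955 (1996).

[6] J. C. Xavier, arXiv:1002.0531; M. Dalmonte, E. Ercolessi and L. Taddia, arXiv:1201.3305.

[7] L. Pitaevskii and S. Stringari, J. Low Temp. Phys. **85**, 377 (1991); B. S. Shastry, J. Phys. A **25**, L249 (1992); T. Momoi, J. Stat. Phys. **85**, 193 (1996).

[8] E. Lieb, T. Schultz and D. Mattis, Ann. Phys. **16**, 407 (1961).

[9] I. Affleck and E. H. Lieb, Lett. Math. Phys. **12**, 57 (1986).

[10] F. Michaud, S. R. Manmana and F. Mila, arXiv:1301.5719.

[11] E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).

[12] T. D. Lee and C. N. Yang, Phys. Rev. **87**, 410 (1952); T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970).

[13] M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971).

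[14] B. Wong, S. Bravyi, D. Gosset and Y. Liu, arXiv:2602.03605, Sec. 2.

[15] C. Rayudu and J. Takahashi, arXiv:2607.10765; S. Bravyi, D. Gosset, Y. Liu and B. Wong, arXiv:2607.14401; D. Wei, arXiv:2609.26802.

[16] J. L. Lebowitz, Commun. Math. Phys. **28**, 313 (1972); B. Simon, *ibid.* **31**, 127 (1973); C. M. Newman, *ibid.* **74**, 119 (1980).

[17] A. Grinshpan, D. S. Kaliuzhnyi-Verbovetskyi, V. Vinnikov and H. J. Woerdeman, Multidim. Syst. Signal Process. **27**, 1 (2016), arXiv:1306.6655. The theorem extends work of A. Kummert.

[18] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978); T. Kennedy, E. H. Lieb and B. S. Shastry, *ibid.* **53**, 1019 (1988).

[19] O. A. McBryan and T. Spencer, Commun. Math. Phys. **53**, 299 (1977). For quantum systems at positive temperature see T. Koma and H. Tasaki, Phys. Rev. Lett. **68**, 3248 (1992).

[20] D. A. Yarotsky, J. Stat. Phys. **118**, 119 (2005).

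[21] J. Fröhlich and P.-F. Rodriguez, arXiv:1205.6643.

[22] O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2* (Springer, 1997), Secs. 5.3.3, 6.2.1 and 6.2.7.

[23] H. Tasaki, Phys. Rev. Lett. **121**, 140604 (2018).

[24] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994); M. Aizenman, S. Goldstein and J. L. Lebowitz, J. Stat. Phys. **103**, 601 (2001).
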